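\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\setm}{\smallsetminus}

\title{Waking a Network and the Cost of Determinism\\ in Message-Efficient Spanning Tree Construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When each node of an $n$-node network knows the identifiers of its neighbors, a spanning tree can be built with $\tO(n)$ short messages. The algorithm that achieves this, due to King, Kutten, and Thorup, tosses coins and needs all nodes to start together. This work asks what each of the two assumptions is worth.

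We prove that if only the source is awake at the start, then the randomized message complexity of broadcast has exponent exactly $3/2$. We then show that a deterministic algorithm pays this price even when all nodes start together: building a spanning tree takes $n^{3/2-\eps}$ messages, for every $\eps>0$, if the nodes know only a polynomial upper bound on $n$. If they know $n$ exactly, it takes $\Omega(n^{6/5}/\log^4 n)$ messages. These bounds cover all polynomial-round algorithms, with identifiers from a polynomial range. The deterministic bounds use a sunflower-type argument to find blocks of nodes that behave as though asleep, and then lift the hard instance for a single source onto these blocks.
\end{abstract}

\section{Introduction}

How many messages must be sent to reach every node of an unknown network? Flooding uses $O(m)$ messages on a network with $n$ nodes and $m$ edges, and for a long time this was believed to be optimal. Awerbuch, Goldreich, Peleg, and Vainish~\cite{AGPV90} studied the question in the $\mathrm{KT}_1$ model, where every node starts out knowing its neighbors' identifiers. They proved an $\Omega(m)$ bound for algorithms that only compare identifiers, and for general deterministic algorithms when identifiers come from an enormous universe. Twenty-five years later, King, Kutten, and Thorup~\cite{KKT15} showed that with identifiers of ordinary size, $O(n\log n)$ messages suffice to build a spanning tree, and hence to broadcast.

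Their algorithm rests on two assumptions. The first is \emph{randomness}: a partial tree finds an outgoing edge by adding up random linear sketches of its nodes' neighborhoods, so that internal edges cancel. The second is a \emph{simultaneous start}: every node begins work in round one, whereas broadcast as posed in~\cite{AGPV90} is initiated by a single processor. King, Kutten, and Thorup asked whether a deterministic or Las Vegas algorithm can also use $o(m)$ messages, and what the nodes need to know about $n$. To our knowledge, no lower bound of the form $n^{1+\Omega(1)}$ has been published for general polynomial-round algorithms with polynomial identifiers when either assumption is dropped.

Finding an outgoing edge is a form of the \emph{element extraction} problem, which asks for any member of a set that is accessed through sketches. Chakrabarti and Stoeckl~\cite{CS21} proved deterministic query lower bounds for that problem by the following plan. They use a sunflower to find disjoint blocks of coordinates that the algorithm treats identically, and then lift a smaller hard instance onto the blocks. We carry this plan over to networks. It shows that the two assumptions are linked: a deterministic algorithm can be made to forfeit its simultaneous start.

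\subsection{Our Results and Techniques}

Throughout, identifiers lie in $[N]$, messages have $O(\log N)$ bits, and algorithms run for $N^{O(1)}$ synchronous rounds. Some time bound is needed, since otherwise information can be encoded for free in long silences. Formal definitions are in Section~\ref{sec:prelim}.

We first determine the exponent for randomized broadcast with a \emph{single start}, where a node other than the source cannot send until it has received a message. In these two theorems the nodes know $n$, and $50n\le N\le n^{O(1)}$.

\begin{theorem}\label{thm:wake}
Every single-start broadcast algorithm with success probability at least $0.95$ sends $\Omega(n^{3/2}/\log n)$ messages in expectation on some $n$-node network.
\end{theorem}

\begin{theorem}\label{thm:upper}
For every $\eps>0$, there is a single-start broadcast algorithm with success probability $1-o(1)$ that sends $O(n^{3/2+\eps})$ messages in expectation.
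\end{theorem}

Our main result transfers the lower bound to deterministic algorithms with a simultaneous start. The algorithm of~\cite{KKT15} uses its bound on $n$ only to set timers and error probabilities, so any polynomial upper bound gives it $\tO(n)$ messages. Under the same knowledge, we prove the following.

\begin{theorem}\label{thm:main}
Fix $0<\eps<1/2$ and let $N$ be large. Every deterministic simultaneous-start spanning tree algorithm that is given only $N$ sends at least $n^{3/2-\eps}$ messages on some network whose size $n$ satisfies $N^{\eps/3}\le n\le N$.
\end{theorem}

A polynomial separation survives when the nodes know the exact size of the network.

\begin{theorem}\label{thm:exact}
Fix $\delta>0$. Let $2n\le N\le n^{O(1)}$ and $n^\delta\le d\le n$. Every deterministic simultaneous-start spanning tree algorithm that is given $n$ and $N$ sends $\Omega(n\,d^{1/5}/\log^4 n)$ messages on some network with $n$ nodes and $O(nd)$ edges.
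\end{theorem}

Taking $d=n$ gives $\Omega(n^{6/5}/\log^4 n)$. Taking $d=n^\eps$ shows that no deterministic algorithm uses $\tO(n+m^{1-\eps})$ messages, for any $\eps>0$. Both deterministic bounds also apply to minimum spanning trees.

The hard instance for Theorem~\ref{thm:wake} gives each of $\Theta(n)$ nodes one sleeping \emph{pendant} neighbor, hidden among many ordinary neighbors. The ordinary neighbors form about $\sqrt n$ bundles of about $\sqrt n$ nodes each. With far fewer than $n^{3/2}$ messages, a typical bundle sends much less than one bit per pendant, so it gives almost no help to a typical searcher. The searcher is then left to solve set disjointness on its own.

With a simultaneous start, a pendant node would simply announce itself. We therefore replace it by a \emph{sleeper}: a block of nodes that has outgoing edges, but runs exactly as if it were an entire network until somebody contacts it. To build one, we run the algorithm on a small random graph. Each node keeps a \emph{kernel} of its neighbors and trades the remaining \emph{petal} for a set of outsiders on which it behaves identically. This is the sunflower step of~\cite{CS21}, with two new difficulties. The number of rounds is too large to eliminate them one at a time, and the two endpoints of each edge must agree on whether it is in the kernel. We handle both by growing one common kernel, using the theorem of Park and Pham~\cite{PP24}. Finally, we lift the pendant instance so that its nodes become blocks and every ordinary neighbor looks like a sleeper.

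We do not answer the $o(m)$ question of~\cite{KKT15} in full. A deterministic algorithm with $n^{2-\Omega(1)}$ messages on dense graphs remains possible, and our proofs do not cover Las Vegas algorithms with a simultaneous start. Theorem~\ref{thm:upper} shows that a reduction from randomized single-start broadcast cannot give an exponent above $3/2$.

\subsection{Related Work and Connections}

When nodes do not know their neighbors' identifiers, $\Omega(m)$ messages are needed even with randomness~\cite{KPPRT15}. In $\mathrm{KT}_1$, the result of~\cite{KKT15} has been followed by time--message tradeoffs~\cite{GK18,GP18,IKM26} and by an asynchronous algorithm with $\tO(n^{3/2})$ messages~\cite{MK18}. These algorithms are randomized, and they rely on nodes acting before they have been contacted.

The closest lower bounds in $\mathrm{KT}_1$ restrict the running time severely. Robinson~\cite{Rob21} proved such bounds for spanners. Robinson and Tan~\cite{RT25} showed that waking a network in $k+1$ rounds takes $\Omega(n^{1+1/k})$ messages, also by hiding sleeping pendant nodes. They showed as well that $O(n\log n)$ messages of \emph{unbounded} length suffice. Thus Theorem~\ref{thm:wake} is a consequence of limited bandwidth.

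In distributed sketching, each node sends one message to a referee. Nelson and Yu~\cite{NY19} introduced the device of a small set of shared neighbors whose messages say little about a typical other node. Our bundles are an interactive version of that device. Robinson and Tan~\cite{RT26} recently proved that deterministic sketches for connectivity need $\Omega(n^{1/3})$ bits, by exchanging part of a neighborhood without changing its sketch. Their bound concerns a single round and does not apply to interactive algorithms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Various Definitions}

A \emph{network} is a connected graph whose nodes are elements of $[N]$. Each node knows its own identifier, its neighbor set, and the stated global parameters. In each round it may send one message over each incident edge. Local computation is unlimited. We extend every algorithm arbitrarily to invalid inputs, keeping its bounds on rounds and message length, so that it can be run on any graph. Logarithms are to base $2$.

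Fix $\ell=\Theta(\log N)$ large enough for the following. A list of $z$ messages, each with its round, sender, and recipient, together with $O(\log N)$ further bits, has a prefix-free encoding of at most $\ell(z+1)$ bits.

An algorithm is \emph{spanning} if, on every valid input, the edges that carry messages form a connected spanning subgraph. A spanning tree algorithm becomes spanning if we append a round in which a message crosses each tree edge. This costs at most $2n$ messages, which is negligible in all our bounds.

\subsection{Useful Results from Combinatorics and Communication Complexity}

A \emph{cover} of a set family $\cF$ is a family $\cC$ such that every member of $\cF$ contains a member of $\cC$. We call $\cF$ \emph{$\theta$-small} if it has a cover with $\sum_{T\in\cC}\theta^{|T|}\le 1/2$. The members of such a cover are nonempty. The next theorem grew out of the improved sunflower lemma of Alweiss, Lovett, Wu, and Zhang~\cite{ALWZ21}.

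\begin{theorem}[Park--Pham~\cite{PP24}]\label{thm:pp}
There is a constant $C\ge2$ with the following property. Let $|U|=u\ge2$, and let $\cF\subseteq 2^U$ be an increasing family other than $\varnothing$ and $2^U$. Let $p_c$ be such that a set containing each element independently with probability $p_c$ lies in $\cF$ with probability $1/2$. Then $\cF$ is $p_c/(C\log u)$-small.
\end{theorem}

The \emph{blocker} $\cL^*$ of a family $\cL\subseteq2^U$ consists of the subsets of $U$ that meet every member of $\cL$.

\begin{lemma}\label{lem:dual}
Let $\theta=1/(2C\log u)$. For every $\cL\subseteq 2^U$, at least one of $\cL$ and $\cL^*$ is $\theta$-small.
\end{lemma}
\begin{proof}
A set contains a member of $\cL$ if and only if its complement is not in $\cL^*$. So one of two increasing families, the upward closure of $\cL$ or the family $\cL^*$, contains at most half of all subsets of $U$. That family is either empty or has $p_c\ge1/2$. In both cases it is $\theta$-small.
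\end{proof}

\begin{theorem}[\cite{KS92,Raz92}]\label{thm:disj}
Suppose Alice and Bob hold $p$-element sets $a,b\subseteq[4p-1]$ with $|a\cap b|\le1$. Every public-coin protocol that decides whether they intersect, with error bounded below $1/2$ by a constant, communicates $\Omega(p)$ bits.
\end{theorem}

\subsection{Our Lifting Framework}

Fix integers $k\ge p\ge2$, and put $R=3p^2+200k$. A \emph{block system} consists of pairwise disjoint nonempty sets
\[
Y_0,Y_1,\ldots,Y_k,\ Z_1,\ldots,Z_R\subseteq[N],
\]
together with two objects for each $(i,j)\in[R]\times[k]$: a connected graph $K_{ij}$ on $Z_i$, and a nonempty set $E_{ij}$ of edges between $Z_i$ and $Y_j$. A block system defines a random network, as follows.

\begin{enumerate}
\item Choose uniformly random disjoint \emph{bundles} $D_1,\ldots,D_p\subseteq[R]$, each of size $3p-1$. Let $D$ be their union.
\item For $j\in[k]$ and $r\in[p]$, independently choose a uniform $(p-1)$-subset $P_{jr}\subseteq D_r$.
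\item Independently of the sets $P_{jr}$, choose uniformly random distinct $w_1,\ldots,w_k\in[R]\setm D$.
\item Take a fixed path through $Y_0\cup\cdots\cup Y_k$. For each $i\in D$, add a fixed path on $Z_i$ and join one of its ends to a fixed node of $Y_0$.
\item For each $j\in[k]$, add the block $Z_{w_j}$ with the graph $K_{w_jj}$. Add the edges $E_{ij}$ for every $i\in\{w_j\}\cup\bigcup_r P_{jr}$.
\end{enumerate}

The remaining blocks $Z_i$ are absent. The network is connected, and all edges leaving the \emph{pendant} $Z_{w_j}$ go to $Y_j$. The neighborhoods of the nodes in $Y_j$ depend only on the set $\{w_j\}\cup\bigcup_rP_{jr}$. They do not single out $w_j$ within it.

\begin{definition}
In a run of an algorithm, $Y_j$ \emph{finds its pendant} if some message passes between $Y_j$ and $Z_{w_j}$, and in the first round in which this happens, all such messages are sent by $Y_j$.
\end{definition}

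\section{Randomized Algorithms with a Single Start}

The following lemma underlies all three lower bounds. It holds for both kinds of start. If there is a source, it is a fixed node of $Y_0$.

\begin{lemma}[Pendant lemma]\label{lem:pendant}
There is a constant $c_0>0$ such that the following holds for every block system with $p\ge\ell/c_0$. Suppose that a deterministic algorithm sends at most $M:=c_0kp/\ell$ messages in expectation on the random network. Then, for a uniformly random $j\in[k]$, the probability that $Y_j$ finds its pendant is at most $3/4$.
\end{lemma}

\begin{proof}
Assume otherwise. We first show that a typical $Y_j$ gets little help from a typical bundle. We then extract a protocol for disjointness.

\medskip\noindent\emph{Step 1: information.}
Fix $r\in[p]$. Let $\sigma$ consist of all the bundles and all the sets $P_{jr'}$ with $r'\ne r$. Let $X_j=(P_{jr},w_j)$ and $X=(X_1,\ldots,X_k)$. Given $\sigma$, the $X_j$ are dependent only because the $w_j$ are distinct. With $R'=R-|D|\ge200k$, we have
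\[
\Psi:=\sum_j\Ent(X_j\mid\sigma)-\Ent(X\mid\sigma)
=\log\frac{(R')^k}{R'(R'-1)\cdots(R'-k+1)}\le k\log\frac{200}{199}\le\frac{k}{100}.
\]

Let $\Pi$ list all messages between distinct blocks, round by round. Split each round into $k+2$ possibly empty \emph{pieces}, in a fixed order:
\begin{itemize}
\item for each $j\in[k]$, the messages sent from $Y_j$ or $Z_{w_j}$, which we say are \emph{owned} by $j$;
\item the messages sent from the blocks $Z_i$ with $i\in D_r$;
\item all remaining messages.
\end{itemize}
Write $\Pi=(\mu_1,\mu_2,\ldots)$ for the sequence of pieces. The behavior of a block is determined by its nodes' neighborhoods and the messages that have entered it. Hence, given $\sigma$ and the earlier pieces, a piece owned by $j$ is a function of $X_j$, and a piece of the third kind is constant. Define
\[
\eta_{jr}=\sum_{t:\ \mu_t\text{ not owned by }j}\Inf(\mu_t;X_j\mid\sigma,\mu_{<t}).
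\]
By subadditivity of entropy and the chain rule,
\begin{equation}\label{eq:info}
\sum_j\Inf(\Pi;X_j\mid\sigma)\le\Psi+\Inf(\Pi;X\mid\sigma)\le\Psi+\sum_t\Ent(\mu_t\mid\sigma,\mu_{<t}).
\end{equation}
If $j$ owns $\mu_t$, then $\Ent(\mu_t\mid\sigma,\mu_{<t})=\Inf(\mu_t;X_j\mid\sigma,\mu_{<t})$. Cancel these terms from both sides of \eqref{eq:info}. What remains on the left is $\sum_j\eta_{jr}$. What remains of the sum on the right is at most the entropy of the list of all pieces of the second kind. This is at most $\ell(1+M_r)$, where $M_r$ is the expected number of messages sent by the blocks of bundle $r$.

Since $\sum_rM_r\le M$, the average of $\eta_{jr}$ over $j$ and $r$ is at most
\[
\frac1{100}+\frac{\ell(1+M/p)}{k}\le\frac1{100}+2c_0\le\frac1{50},
\]
provided that $c_0\le1/200$.

\medskip\noindent\emph{Step 2: simulation.}
For a pair $(j,r)$, consider the following simulated run. Draw $(\sigma,X_j)$ from its true distribution. Compute each piece owned by $j$ according to the algorithm. Draw every other piece from its true conditional distribution given only $\sigma$ and the earlier pieces. After a history of probability zero, take that piece to be empty. Messages addressed along nonexistent edges are ignored.

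By the chain rule, the Kullback--Leibler divergence of the true law of $(\sigma,X_j,\Pi)$ from the simulated law is exactly $\eta_{jr}$. By Pinsker's inequality and concavity, the statistical distance between the two laws averages at most $\sqrt{1/100}=0.1$ over $(j,r)$.

Let $\mathcal E$ be the event that $Y_j$ finds its pendant and that at most $40M/k$ messages of $\Pi$ have an endpoint in $Y_j$. For random $j$, the expected number of such messages is at most $2M/k$. So $\mathcal E$ has true probability greater than $0.75-0.05$. We may therefore fix $(j,r)$ for which $\mathcal E$ has probability at least $0.6$ in the simulated run.

\medskip\noindent\emph{Step 3: disjointness.}
Let Alice and Bob hold $a$ and $b$ as in Theorem~\ref{thm:disj}. They use public coins to draw the bundles $D_{r'}$ and all the sets $P_{j'r'}$ with $r'\ne r$. They also draw a uniform injection
\[
\pi\colon[4p-1]\to[R]\setm\bigcup_{r'\ne r}D_{r'}.
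\]
Bob sets $D_r=\pi([4p-1]\setm b)$, so he knows $\sigma$. Alice uses $\pi(a)$ in the role of $P_{jr}\cup\{w_j\}$, so she knows the neighborhoods of all nodes in $Y_j$. If $|a\cap b|=1$, then setting $P_{jr}=\pi(a\setm b)$ and $\{w_j\}=\pi(a\cap b)$ gives $(\sigma,X_j)$ its true distribution.

Alice runs $Y_j$, and Bob samples the pieces not owned by $j$. To skip silent rounds, Alice announces the next round in which a message would leave $Y_j$ if none arrived first. Bob advances until that round, or until a message for $Y_j$ appears. They exchange the messages of that round that involve $Y_j$, and repeat. They accept if Alice sends a message to a block $Z_i$ with $i\notin D$. They reject if the run ends, or if more than $40M/k$ messages would have to be exchanged first.

If $a\cap b=\varnothing$, then $\pi(a)\subseteq D$ and they never accept. Suppose that $|a\cap b|=1$. On the event $\mathcal E$, the pendant sends nothing to $Y_j$ until it has been contacted. The protocol thus agrees with the simulated run up to that contact, and accepts. This has probability at least $0.6$. The communication is $O(\ell(1+M/k))=O(c_0p)$ bits, which contradicts Theorem~\ref{thm:disj} when $c_0$ is small enough.
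\end{proof}

\begin{theorem}[Restatement of Theorem~\ref{thm:wake}]
Single-start broadcast with success probability $0.95$ requires $\Omega(n^{3/2}/\log n)$ messages in expectation.
\end{theorem}
\begin{proof}
Put $p=\lfloor\sqrt{(n-1)/5}\rfloor$ and $k=p^2$. Let every block other than $Y_0$ be a single node, and choose $|Y_0|$ so that the network has exactly $n$ nodes. At most $n+R\le50n$ identifiers are needed.

Suppose that the algorithm sends at most $c_0kp/(4\ell)$ messages in expectation on every network. By Markov's inequality, applied twice, we can fix its coins so that on the random network it sends at most $c_0kp/\ell$ messages in expectation and succeeds with probability at least $4/5$. A sleeping pendant cannot send first, so in a successful run every $Y_j$ finds its pendant. This contradicts Lemma~\ref{lem:pendant}.
\end{proof}

\section{Deterministic Algorithms with a Simultaneous Start}

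Fix a deterministic algorithm $\cA$ and its global parameters. We construct blocks that imitate sleeping nodes.

\begin{definition}[Sleeper]
Let $S\subseteq U\subseteq[N]$. Consider a connected graph on $S$ together with a nonempty set of edges between $S$ and $U\setm S$. This is a \emph{$B$-sleeper} if, in every network that gives the nodes of $S$ exactly these neighborhoods, at least one of the following holds.
\begin{enumerate}
\item[(i)] The nodes of $S$ send at least $B$ messages.
\item[(ii)] No message leaves $S$ in any round up to and including the first round in which a message enters $S$. If none ever enters, none leaves.
\end{enumerate}
The sleeper is \emph{perfect} if (ii) always holds.
\end{definition}

Let $u\ge\ell^4$ be sufficiently large, take $\theta$ from Lemma~\ref{lem:dual}, and set
\begin{equation}\label{eq:par}
h=\Big\lfloor\frac{\theta u}2\Big\rfloor,\qquad q=\frac{\theta}{18},\qquad
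B=\Big\lfloor\frac{qh^2}{128\,\ell}\Big\rfloor=\Theta\Big(\frac{u^2}{\ell\log^3u}\Big).
\end{equation}
Note that $q\log u\le1/72$ and $\ell=o(qh)$.

\begin{lemma}[Sleeper lemma]\label{lem:sleeper}
Let $U\subseteq[N]$ have size $u$, and let $S$ be a uniformly random $h$-subset of $U$. With probability at least $0.99$, there is a $B$-sleeper for $(S,U)$. If $\cA$ sends fewer than $B$ messages on every $h$-node network, then the sleeper can be taken to be perfect.
\end{lemma}

\begin{proof}
Let $G$ be the graph on $S$ that contains the path through $S$ in increasing order, and contains every other pair independently with probability $q$. Run $\cA$ on $G$. Order the messages by the triple (round, sender, recipient). The \emph{cutoff} is the triple of the $B$th message, or $\infty$ if there are fewer than $B$ messages.

The \emph{record} $\rho_x$ of a node $x$ consists of the cutoff, the degree of $x$, and the messages that $x$ sends or receives up to and including the cutoff. Write $|\rho|$ for the encoded length of a record, so that $\sum_\rho2^{-|\rho|}\le1$. Then
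\begin{equation}\label{eq:L}
L:=\sum_{x\in S}|\rho_x|\le\ell(2B+h),\qquad\text{and so}\qquad L+h\le qh^2/32.
\end{equation}

For $x\in U$ and any record $\rho$, let $\cF(x,\rho)$ be the family of sets $X\subseteq U\setm\{x\}$ that are \emph{consistent} with $\rho$. This means that $X$ has the recorded size and contains the other endpoint of every recorded message. It also means that node $x$, with neighbor set $X$ and the recorded incoming messages, sends exactly the recorded outgoing messages up to the cutoff. These families are defined without reference to $S$ or $G$.

\medskip\noindent\emph{Consistent neighborhoods suffice.}
Suppose that in some network each $x\in S$ has its neighbor set in $\cF(x,\rho_x)$. Let $t_0$ be the first round in which a message enters $S$, or $\infty$ if there is none. By induction on rounds, through round $t_0$ and up to the cutoff, the nodes of $S$ send exactly the messages that they sent in $G$. All of these stay inside $S$. If the cutoff is finite and falls in a round at most $t_0$, then (i) holds. Otherwise (ii) holds. In particular, (ii) always holds when the cutoff is $\infty$.

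It remains to find consistent neighborhoods that agree with one another inside $S$, keep $S$ connected, and include an edge leaving $S$.

\medskip\noindent\emph{Growing a common kernel.}
For $Q,\Gamma\subseteq U\setm\{x\}$, define the family of available petals
\[
\cL(x,\rho,Q,\Gamma)=\{P\subseteq U\setm(\{x\}\cup Q\cup\Gamma):\ Q\cup P\in\cF(x,\rho)\}.
\]
By Lemma~\ref{lem:dual}, this family or its blocker is $\theta$-small. For each tuple $(x,\rho,Q,\Gamma)$, fix in advance a cover $\cC(x,\rho,Q,\Gamma)$ that witnesses this. The tuple has \emph{type 1} if the chosen cover is for $\cL$, and \emph{type 2} if it is for $\cL^*$.

We maintain a kernel $K\subseteq E(G)$, initially the path, and sets $\Gamma_x\subseteq S$, initially empty. Write $Q_x$ for the set of $K$-neighbors of $x$, and write $\cL_x$ and $\cC_x$ for the family and cover at $(x,\rho_x,Q_x,\Gamma_x)$. We keep the invariant that every $G$-neighbor of $x$ in $\Gamma_x$ lies in $Q_x$. It implies that the true petal $N_G(x)\setm Q_x$ belongs to $\cL_x$.

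Call $x\in S$ \emph{stuck} if every member of $\cL_x$ meets $S$. While some node is stuck, take the smallest such $x$ and do the following.
\begin{itemize}
\item \emph{Type 1.} The true petal contains some $T\in\cC_x$. Add the edges between $x$ and $T$ to $K$.
\item \emph{Type 2.} The set $S\setm(\{x\}\cup Q_x\cup\Gamma_x)$ lies in $\cL_x^*$, so it contains a member of $\cC_x$. Let $T$ be the lexicographically first such member. Add $T$ to $\Gamma_x$, and add the edges of $G$ between $x$ and $T$ to $K$.
\end{itemize}
Each step preserves the invariant and enlarges $K$ or some $\Gamma_x$, so the process ends. The next two claims concern its final state. The first uses the randomness of $S$, and the second uses that of $G$.

\begin{claim}\label{clm:gamma}
With probability at least $1-1/u$ over $S$, for every $G$ and every $x\in S$,
\[
|\Gamma_x|\le|\rho_x|+3|Q_x|\log u+3\log u.
\]
\end{claim}
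\begin{proof}
A \emph{history} for $x\in U$ consists of a record $\rho$, a chain $Q^1\subseteq\cdots\subseteq Q^z\subseteq U\setm\{x\}$ with $1\le z\le u$, and pairwise disjoint sets
\[
T^i\in\cC(x,\rho,Q^i,T^1\cup\cdots\cup T^{i-1}),\qquad i=1,\ldots,z.
\]
The type 2 steps at $x$, if there are any, form a history whose union $\Gamma=\bigcup_iT^i$ lies in $S$. Give each history the score $2^{|\Gamma|-|\rho|}\,u^{-3|Q^z|}$.

For a fixed history, $\Pr[\Gamma\subseteq S]\le(h/u)^{|\Gamma|}\le(\theta/2)^{|\Gamma|}$. For a fixed record and chain, the sum of $\theta^{|\Gamma|}$ over all choices of $T^1,\ldots,T^z$ is at most $2^{-z}$. For fixed $z$, there are at most $u^{2v}$ chains with $|Q^z|=v$, since we need only name each element and the step at which it enters. Thus the expected total score of the histories for $x$ with $\Gamma\subseteq S$ is at most
\[
\sum_\rho2^{-|\rho|}\ \sum_{z\ge1}2^{-z}\ \sum_{v\ge0}u^{-v}\le2.
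\]
Sum over $x\in U$ and apply Markov's inequality. With probability at least $1-1/u$, every history with $\Gamma\subseteq S$ has score at most $2u^2\le u^3$. Taking logarithms and using $Q^z\subseteq Q_x$ proves the claim.
\end{proof}

\begin{claim}\label{clm:kernel}
Let $\gamma=\sum_x|\Gamma_x|$. For every $S$, with probability at least $1-1/u$ over $G$,
\[
|K|\le h+L+3q\gamma+\log u.
\]
\end{claim}
\begin{proof}
Fix $S$ and any tuple of records. The current $K$ and sets $\Gamma_x$ determine the next stuck node, its type, and, in type 2, the set $T$. So the possible runs of the process form a finite tree that does not depend on $G$. A type 1 step branches on $T\in\cC_x$, and we give that branch weight $(2q)^{|T|}$. A type 2 step branches on the set $T'\subseteq T$ of neighbors of $x$, and we give that branch weight $(2q)^{|T'|}(1+2q)^{-|T|}$.

Since $2q\le\theta$, the weights at each branching sum to at most $1$. Hence the products of weights along root-to-leaf paths also sum to at most $1$. If a path adds $\kappa$ edges to the initial kernel, then its product is $(2q)^\kappa(1+2q)^{-\gamma}$, and $G$ contains those edges with probability $q^\kappa$.

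Now sum $2^{\kappa-L}(1+2q)^{-\gamma}$ over all tuples of records and all leaves whose kernel lies in $G$. Since $2^{-L}$ sums to at most $1$ over tuples of records, this sum has expectation at most $1$. With probability at least $1-1/u$, the term belonging to the actual run is therefore at most $u$. The claim follows from $|K|\le h+\kappa$ and $\log(1+2q)\le3q$.
\end{proof}

With probability $1-o(1)$, both claims hold and $G$ has at least $qh^2/4$ edges. Summing Claim~\ref{clm:gamma} over $x$ gives $\gamma\le L+6|K|\log u+3h\log u$. Since $q\log u\le1/72$, we get $3q\gamma\le L+|K|/4+h/8$. Substituting into Claim~\ref{clm:kernel} and using \eqref{eq:L} yields
\[
|K|\le3(L+h)\le\frac{3qh^2}{32}<|E(G)|.
\]

No node is stuck at the end, so each $x\in S$ has a petal $P_x\in\cL_x$ disjoint from $S$. Give $x$ the neighbor set $Q_x\cup P_x\in\cF(x,\rho_x)$. The graph inside $S$ is $K$, which is connected. Some node $x$ is an endpoint of an edge of $G$ outside $K$. Since all members of $\cF(x,\rho_x)$ have the same size, its petal $P_x$ is nonempty. We have constructed a $B$-sleeper. Under the additional hypothesis of the lemma, the cutoff is $\infty$, and the sleeper is perfect.
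\end{proof}

We now lift the pendant instance onto sleepers.

\begin{lemma}[Lifting lemma]\label{lem:lift}
Let $\cA$ be spanning, and let $u,h,B$ be as in \eqref{eq:par}. Let $k\ge p\ge\ell/c_0$, and suppose that $n$ satisfies
\[
n>ku+3hp^2\qquad\text{and}\qquad n+Rh\le N.
\]
If $\cA$ is given the network size, assume that it is given $n$. Then there is a network with $n$ nodes and $O(n+kp^2u^2)$ edges on which $\cA$ sends more than $\min\{c_0kp/\ell,\ kB/5\}$ messages. If $\cA$ sends fewer than $B$ messages on every $h$-node network, then the bound improves to $c_0kp/\ell$.
\end{lemma}
\begin{proof}
Choose the blocks as uniformly random disjoint subsets of $[N]$, with $|Z_i|=h$ and with $|Y_j|=u-h$ for $j\ge1$. Choose $|Y_0|$ so that the random network has exactly $n$ nodes. The two assumed inequalities make this possible.

Given $U=Z_i\cup Y_j$, the block $Z_i$ is a uniform $h$-subset of $U$. By Lemma~\ref{lem:sleeper}, we may fix the blocks so that at least a $0.99$ fraction of the pairs $(i,j)$ admit a sleeper. For these pairs, let $K_{ij}$ and $E_{ij}$ be the internal and outgoing edges of the sleeper. For the other pairs, choose them arbitrarily. Each $Y_j$ meets at most $p^2$ of the sets $E_{ij}$, and each of these has at most $u^2$ edges. This gives the stated edge count.

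Suppose that $\cA$ respects the stated message bound on every network in the support. For uniform $j$, the pair $(w_j,j)$ is uniform on $[R]\times[k]$, so $Z_{w_j}$ is a sleeper with probability at least $0.99$. Since $\cA$ is spanning, some message passes between $Z_{w_j}$ and $Y_j$. Hence, for a sleeper, alternative (ii) implies that $Y_j$ finds its pendant.

In any run with at most $kB/5$ messages, at most $k/5$ pendants satisfy alternative (i). With perfect sleepers, this exception does not arise. In both cases $Y_j$ finds its pendant with probability at least $0.79$, contradicting Lemma~\ref{lem:pendant}.
\end{proof}

The two deterministic theorems differ only in how large the sleepers must be.

\begin{theorem}[Restatement of Theorem~\ref{thm:main}]
A deterministic spanning tree algorithm that is given only $N$ sends at least $n^{3/2-\eps}$ messages on some network with $N^{\eps/3}\le n\le N$.
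\end{theorem}
\begin{proof}
Make the algorithm spanning and put $u=\lceil N^{\eps/2}\rceil$. Then $h\ge N^{\eps/3}$ and $B=h^{2-o(1)}$. If the algorithm sends at least $B$ messages on some $h$-node network, then that network proves the theorem.

Otherwise, put $n=\lfloor N/2\rfloor$, $p=\lfloor\sqrt{N/(4u)}\rfloor$, and $k=p^2$. Since $ku\le N/4$ and $h=o(u)$, the conditions of Lemma~\ref{lem:lift} hold. On some $n$-node network, the number of messages exceeds
\[
\frac{c_0p^3}{\ell}=\Omega\Big(\frac{N^{3/2-3\eps/4}}{\log N}\Big).
\]
For large $N$, this is more than $n^{3/2-\eps}+2n$.
\end{proof}

\begin{theorem}[Restatement of Theorem~\ref{thm:exact}]
A deterministic spanning tree algorithm that is given $n$ sends $\Omega(n\,d^{1/5}/\log^4n)$ messages on some network with $n$ nodes and $O(nd)$ edges.
\end{theorem}
\begin{proof}
Make the algorithm spanning. Put $u=\lfloor(d/2)^{1/5}\rfloor$, $p=u^2$, and $k=\lfloor n/(2u)\rfloor$. Then $k\ge p^2$ and $ku\le n/2$. Since $h=o(u)$, we have $Rh=o(n)$, so the conditions of Lemma~\ref{lem:lift} hold with $N\ge2n$. The resulting network has $O(n+ku^6)=O(nd)$ edges. Both $kp/\ell$ and $kB$ are $\Omega(nu/\log^4n)$, which dominates the $2n$ appended messages.
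\end{proof}

\section{Upper Bounds}

This section proves Theorem~\ref{thm:upper}. We obtain $\tO(n^{3/2+4\eps})$ messages for each fixed $0<\eps\le1/8$, and the theorem follows by rescaling $\eps$. Here ``with high probability'' means with probability $1-O(n^{-10})$. The random stars and the merging of trees are adapted from~\cite{MK18,KKT15}.

We use public coins. Since there are only $2^{n^{O(1)}}$ inputs, Newman's sampling argument~\cite{New91} replaces them by a fixed list of polynomially many random strings, changing the error and expected cost negligibly. The source picks one string. Every message carries its index, the round number, and the value being broadcast. Thus all awake nodes share coins and a clock.

\subsection{A Schedule that Keeps the Boundary Sparse}

Give each edge an independent \emph{level}, which is at least $j$ with probability $n^{-\eps j}$ for $j=0,1,\ldots$. Put $\Lambda=\lceil12/\eps\rceil$. With high probability, no edge has level $\Lambda$ or more.

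The participants in a call to $\textsc{Sweep}(j)$ are the awake nodes that have not taken part in an earlier $\textsc{Sweep}(j)$. Call this set $W$. The sweep, implemented below, uses only edges of level at least $j$ incident to $W$. It sends a message across every such edge whose other end is asleep when the sweep begins. We call these the \emph{crossing} edges of the sweep.

Let $\textsc{Close}(\Lambda)$ do nothing. For $j<\Lambda$, define
\[
\textsc{Close}(j):\qquad\text{repeat $n$ times: }\ \textsc{Close}(j+1);\ \textsc{Sweep}(j).
\]
The algorithm is $\textsc{Close}(0)$. Each sweep gets a fixed polynomial number of rounds, so the whole schedule has polynomial length and needs no control messages.

If a $\textsc{Sweep}(j)$ wakes nobody, then no edge of level at least $j$ leaves the awake set. At most $n-1$ sweeps wake somebody, so no such edge leaves the awake set after $\textsc{Close}(j)$. In particular, $\textsc{Close}(0)$ wakes the entire network. Each node takes part in at most $\Lambda$ sweeps.

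\begin{lemma}\label{lem:sparse}
Put $\Delta=n^{2\eps}$, and suppose that sweeps behave as specified. With high probability, each sleeping node has at most $\Delta$ crossing edges in each sweep. Consequently, the whole run has at most $n\Delta$ crossing edges.
\end{lemma}
\begin{proof}
Fix a node $w$ other than the source. Until $w$ wakes, the awake sets agree with those obtained by running the schedule with $w$ deleted. Those sets are independent of the levels of the edges at $w$.

When a $\textsc{Sweep}(j)$ begins, $\textsc{Close}(j+1)$ has just ended. So if $w$ is asleep, it has no edge of level above $j$ to the awake set. An edge of level at least $j$ has level above $j$ with probability $n^{-\eps}$. For a fixed set, the probability that $w$ has more than $\Delta$ edges of level at least $j$ into it, and none of higher level, is thus at most $(1-n^{-\eps})^\Delta\le\exp(-n^\eps)$. Take a union bound over nodes and sweeps. A node has crossing edges only in the sweep that wakes it, which gives the total.
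\end{proof}

\subsection{Implementing a Sweep}

Let $F$ be the set of edges of level at least $j$, incident to $W$, that have carried no message before this sweep. Every edge of $F$ either lies inside $W$ or is crossing. Indeed, suppose that $v\in W$ is joined by an edge of level at least $j$ to an awake node outside $W$. That node took part in an earlier $\textsc{Sweep}(j)$, at whose start $v$ was asleep. So the edge has already carried a message.

A node \emph{floods} by sending a message over all its edges in $F$. These edges are then deleted from $F$ at both ends. Nodes woken during the sweep answer probes but do not join $W$. Put $s=C'\log n/\sqrt n$ for a large constant $C'$. The four steps below use fresh coins, and all costs are totals over the whole run.

\paragraph{Step 1: form stars.}
Each node of $W$ becomes a \emph{star} with probability $s$, and the stars flood. Every other node of $W$ attaches itself to a star it has heard from. If it has heard from none, it floods and drops out.

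With high probability, there are $\tO(\sqrt n)$ stars in the whole run, and each node that drops out has at most $\sqrt n$ edges of $F$ inside $W$. This step costs $\tO(n^{3/2}+n\Delta)$ messages.

\paragraph{Step 2: merge.}
A \emph{fragment} is a tree rooted at a star, initially consisting of the star and its attached nodes. Its \emph{outgoing} edges are the edges of $F$ with exactly one end in it. Call it \emph{tidy} if at least half of its outgoing edges are crossing. A union of tidy fragments is tidy.

In one phase, each fragment samples a nearly uniform outgoing edge, by summing linear sketches of polylogarithmic size along its tree~\cite{AGM12,JST11}. It probes that edge and tosses a coin. A fragment that tosses heads merges along its sampled edge if that edge leads to a fragment that tosses tails. The set $F$ does not change in this step.

While an untidy fragment exists, a phase performs a merge with constant probability. There are only $\tO(\sqrt n)$ fragments, so after $\tO(\sqrt n)$ phases all are tidy with high probability. A phase costs $\tO(|W|)$ messages, so this step costs $\tO(n^{3/2})$. By Lemma~\ref{lem:sparse}, the final fragments of all sweeps have at most $2n\Delta$ outgoing edges in total.

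\paragraph{Step 3: remove heavy nodes.}
Each node of a fragment probes each of its edges in $F$ with probability $s$. If some probed edge is outgoing, the node floods, but stays in its tree.

The probes cost $\tO(n^{3/2})$ in expectation. The expected number of nodes that flood is at most $2sn\Delta$, so the floods cost $\tO(n^{3/2}\Delta)$. Afterwards, with high probability, every node of a fragment has at most $\sqrt n$ outgoing edges.

\paragraph{Step 4: recover the remaining edges.}
Hash the identifiers uniformly into $[g]$, where $g=\lceil\sqrt n\,\Delta\rceil$. Place each edge in the bucket named by the unordered pair of its endpoints' hash values. Label each edge with its name and a random $O(\log n)$-bit fingerprint. For each bucket, a fragment computes the XOR of the labels of the $F$-edges in that bucket, taken over all its nodes. Internal edges cancel. An outgoing edge that is alone among the fragment's outgoing edges in its bucket can therefore be read off, and the fingerprints exclude false readings with high probability.

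Fix an outgoing edge. It shares an endpoint with at most $2\sqrt n+\Delta$ other outgoing edges of the fragment, and collides with each of these with probability at most $2/g$. It collides with each remaining one with probability at most $2/g^2$. It is thus alone with probability at least
\[
1-\frac{2(2\sqrt n+\Delta)}{g}-\frac{4n\Delta}{g^2}=1-o(1).
\]
After $O(\log n)$ independent repetitions, the root knows all outgoing edges with high probability. It passes the list to all tree nodes that have children. These notify the endpoints concerned, which send a message across each recovered edge. Every crossing edge has now carried a message, so the sweep meets its specification.

A childless node contributes to at most $g$ buckets, so it sends $\tO(g)$ messages up the tree. A node with children is a star or an endpoint of a merging edge, so there are at most three such nodes per star. Each accounts for $\tO(g^2)$ messages. This step therefore costs
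\[
\tO(ng+\sqrt n\,g^2+n\Delta)=\tO(n^{3/2}\Delta^2)=\tO(n^{3/2+4\eps}).
\]

Finally, even a failed sweep sends only $O(n^3|W|)$ messages, so the failure events contribute $o(1)$ to the expected cost. This proves Theorem~\ref{thm:upper}. \qed

\begin{thebibliography}{KPPRT15}
\bibitem[AGM12]{AGM12} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{SODA}, 2012.
\bibitem[AGPV90]{AGPV90} B.~Awerbuch, O.~Goldreich, D.~Peleg, and R.~Vainish. A trade-off between information and communication in broadcast protocols. \emph{J. ACM}, 37(2):238--256, 1990.
\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.}, 194(3), 2021.
\bibitem[CS21]{CS21} A.~Chakrabarti and M.~Stoeckl. The element extraction problem and the cost of determinism and limited adaptivity in linear queries. arXiv preprint, 2021.
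\bibitem[GK18]{GK18} M.~Ghaffari and F.~Kuhn. Distributed MST and broadcast with fewer messages, and faster gossiping. In \emph{DISC}, 2018.
\bibitem[GP18]{GP18} R.~Gmyr and G.~Pandurangan. Time-message trade-offs in distributed algorithms. In \emph{DISC}, 2018.
\bibitem[IKM26]{IKM26} T.~Izumi, N.~Kitamura, and T.~Masuzawa. Beating quadratic time--message trade-off in distributed minimum spanning tree construction. arXiv:2608.30299, 2026.
\bibitem[JST11]{JST11} H.~Jowhari, M.~Sa\u{g}lam, and G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. In \emph{PODS}, 2011.
\bibitem[KKT15]{KKT15} V.~King, S.~Kutten, and M.~Thorup. Construction and impromptu repair of an MST in a distributed network with $o(m)$ communication. In \emph{PODC}, 2015. arXiv:1502.03320.
\bibitem[KPPRT15]{KPPRT15} S.~Kutten, G.~Pandurangan, D.~Peleg, P.~Robinson, and A.~Trehan. On the complexity of universal leader election. \emph{J. ACM}, 62(1), 2015.
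\bibitem[KS92]{KS92} B.~Kalyanasundaram and G.~Schnitger. The probabilistic communication complexity of set intersection. \emph{SIAM J. Discrete Math.}, 5(4), 1992.
\bibitem[MK18]{MK18} A.~Mashreghi and V.~King. Broadcast and minimum spanning tree with $o(m)$ messages in the asynchronous CONGEST model. In \emph{DISC}, 2018. arXiv:1806.04328.
\bibitem[New91]{New91} I.~Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39(2), 1991.
\bibitem[NY19]{NY19} J.~Nelson and H.~Yu. Optimal lower bounds for distributed and streaming spanning forest computation. In \emph{SODA}, 2019.
\bibitem[PP24]{PP24} J.~Park and H.~T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.}, 37(1), 2024.
\bibitem[Raz92]{Raz92} A.~A. Razborov. On the distributional complexity of disjointness. \emph{Theoret. Comput. Sci.}, 106(2), 1992.
\bibitem[Rob21]{Rob21} P.~Robinson. Being fast means being chatty: The local information cost of graph spanners. In \emph{SODA}, 2021.
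\bibitem[RT25]{RT25} P.~Robinson and M.~M. Tan. Rise and shine efficiently! Tight bounds for adversarial wake-up. Preprint, 2025.
\bibitem[RT26]{RT26} P.~Robinson and M.~M. Tan. Polynomial lower bounds for distributed graph sketching with tiny error: Connectivity and spanning tree construction. arXiv:2609.05795, 2026.
\end{thebibliography}

\end{document}
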